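# A connected singular orbifold isospectral to a manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves that a closed, connected Riemannian orbifold with non-empty singular set can have the same Laplace spectrum on functions as a closed, connected Riemannian manifold. Both spaces are orientable and locally symmetric. The main tool is a criterion for a function to be a ratio of heat traces of connected manifolds. It is proved using quotients of products by binary linear codes and applied by means of identities between theta series.

## 1. Introduction

Let $O$ be a closed, connected Riemannian orbifold and let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of its Laplacian on functions. The heat trace of $O$ is
$$Z_O(t)=\sum_j e^{-\lambda_jt}.$$
Two orbifolds are isospectral precisely when their heat traces agree, and $Z_{O\times O'}=Z_OZ_{O'}$. Call $O$ *singular* if some point has non-trivial isotropy. A long-standing problem asks whether a singular orbifold can be isospectral to a manifold; see [3, 4, 6, 7].

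Several obstructions are known. Dryden, Gordon, Greenwald and Webb [3] showed that a primary singular stratum of odd codimension is audible. Gordon and Rossetti [8] and Sutton [16] excluded pairs with a common homogeneous cover and pairs with isospectral finite covers, respectively. Linowitz and Meyer [11] excluded non-positively curved locally symmetric spaces of simple groups, assuming Schanuel's conjecture.

In the other direction, isospectral singular orbifolds can have different isotropy groups [14, 13], and the spectrum of a manifold can be approximated by spectra of singular orbifolds [4]. Singular orbifolds can also be isospectral to manifolds on $p$-forms for certain $p>0$ [8, 7]. The following theorem settles the problem for functions.

Give $\mathbb{RP}^5$ and $\mathbb{RP}^3$ the round metrics of radii $\frac16$ and $1$. Let $\rho=\operatorname{diag}(-1,-1,1,\dots,1)$ act on each, and define
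$$O_0=(\mathbb{RP}^5\times\mathbb{RP}^3)/\langle(\rho,\rho)\rangle .$$
This orbifold has singular strata of codimensions $4$ and $6$, with isotropy $\mathbb Z/2$.

**Theorem 1.1** (see §6). *There are closed, connected, oriented Riemannian manifolds $M$ and $N$ such that $O_0\times N$ is isospectral to $M$. Both $M$ and $N$ are locally isometric to products of a Euclidean space with round $3$- and $5$-spheres.*

The choice of $O_0$ can be understood as follows. As $t\to0$, the heat trace of a round $\mathbb{RP}^5$ of radius $r$ is a constant times $t^{-5/2}e^{4t/r^2}(1-2t/3r^2)$, up to exponentially small terms. For $O_0$, the singular set changes the polynomial factor $1-24t$ into
$$1-24t+144t^2=(1-12t)^2 .$$
This is the polynomial factor of a product of two $5$-spheres. Thus curvature can imitate the singular set asymptotically.

Most of the paper is concerned with turning this asymptotic coincidence into an exact one while keeping all spaces connected. Sections 3–5 prove a general criterion for a function to have the form $Z_M/Z_N$ (Theorem 5.3), and §6 applies it to $O_0$. The proof uses compactness arguments and gives no explicit bound on $\dim M$.

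Some ingredients have close relatives elsewhere. The quotients in §2 are analogues of Construction A for lattices [2]. The two operations on weights are the series and parallel compositions of the Ising model [10], and Lemma 5.2 is a density statement of the kind found in [15, 5]. The use of Bernstein polynomials in Lemma 3.2 resembles the simulation of one coin by another [12]. The rounding of power series in Theorem 4.2 is in the spirit of [9].

## 2. Preliminaries

### 2.1. Involutions and their weights

From now on, a *manifold* is closed, connected, oriented and locally isometric to a product as in Theorem 1.1. An *involution* is an orientation-preserving isometry of order two. Let $\mathbb K$ be the field of meromorphic functions on $\{\operatorname{Re}t>0\}$, and define the group
$$\mathcal G=\{Z_M/Z_N : M,N\text{ manifolds}\}\subset\mathbb K^\times .$$
Theorem 1.1 asserts that $Z_{O_0}\in\mathcal G$.

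Write
$$\bar x=\frac{1-x}{1+x},\qquad x\oplus y=\frac{x+y}{1+xy},$$
and let $x^{\oplus n}$ denote the $n$-fold $\oplus$-sum. The bar is its own inverse and exchanges multiplication with $\oplus$. Moreover
$$(1+x)(1+\bar x)=2,\qquad \frac{1+x}{1+xz}=\frac{1+\bar z}{1+\bar x\bar z}.\tag{2.1}$$

Let $\sigma$ be an involution of a manifold $P$, and let $Z^\pm$ be the heat traces on even and odd functions. The *weight* of $\sigma$ is $y=Z^-/Z^+$, so that $\bar y=\operatorname{Tr}(\sigma e^{-t\Delta})/Z_P$. One has $0<y<1$ for $t>0$, and $y\to0$ as $t\to\infty$.

Let $B\subset\mathbb K$ be the set of weights of *free* involutions. If $y\in B$, then $\bar y\to0$ as $t\to0$, and
$$1+y=Z_P/Z_{P/\sigma}\in\mathcal G.$$
If $y\in B$ and $y'$ is any weight, the diagonal involution of the product shows that $y\oplus y'\in B$.

### 2.2. Quotients of products

Values of $\mathbb F_2$-linear forms are regarded as the integers $0,1$.

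**Lemma 2.1.** *Let $\ell_1,\dots,\ell_n$ be linear forms separating the points of a finite $\mathbb F_2$-vector space $\Omega$, and let $y_1,\dots,y_n\in B$. For a non-zero linear form $\ell$, put*
$$V_i=\sum_{\ell(e)=i}\ \prod_j y_j^{\ell_j(e)}\qquad(i=0,1).$$
*Then $V_0\in\mathcal G$ and $V_1/V_0\in B$.*

*Proof.* Let $y_j$ be the weight of $(P_j,\sigma_j)$. The group $\mathbb F_2^n$ acts freely on $\prod P_j$. For a subspace $C\subset\mathbb F_2^n$, decomposition into characters shows that the quotient by $C^\perp$ has heat trace
$$\prod_jZ_j^+\cdot\sum_{c\in C}\prod_jy_j^{c_j}.$$
Let $C_0\subset C$ be the images of $\ker\ell\subset\Omega$ under $(\ell_1,\dots,\ell_n)$. The formula for $C_0$ gives $V_0\in\mathcal G$. The group $C_0^\perp/C^\perp$ acts freely on the quotient by $C^\perp$, with weight $V_1/V_0$. ∎

Taking $\Omega=\mathbb F_2$ shows that $B$ is closed under products. Hence $B$ and $\bar B=\{\bar y:y\in B\}$ are both closed under products and $\oplus$.

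## 3. Exact arithmetic with weights

This section shows that sums and products of certain functions of weights can be realised exactly, at the cost of a fixed factor $\eta$.

A *word* is a rational function obtained from independent variables by products and $\oplus$. Given a list of words $p_1,\dots,p_k$, possibly with repetitions, put $\Pi=\prod(1+p_i)$. An *expansion* of a function is an expression for it of the form $\sum_{\alpha\in\{0,1\}^k}c_\alpha p^\alpha$.

Call a rational function *tame* if it is an integer polynomial in words and also an integer polynomial in the functions $1/(1+p)$, where $p$ ranges over words. Tame functions form a ring. If $x$ is tame, then $x$ and $x\Pi$ both have integer expansions for a suitable list. Enlarging the list gives expansions of $x$ and of the new $x\Pi$ with the same non-zero coefficient values.

Define
$$Q(T)=1-T+T^2,\quad \gamma(T)=\frac{1-T^2}{Q(T)},\quad \varpi(T)=\frac{T(1-T)}{Q(T)^2},\quad \chi(T,U)=\frac{\gamma(T)}{1+TU}.$$
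Note that
$$\chi(T,U)=\frac{1-T(T\oplus U)}{Q(T)}.\tag{3.1}$$

**Lemma 3.1.** *The functions $T^i/Q(T)$ for $i=0,1,2$, and the functions $\gamma,\varpi,\chi$, are tame.*

*Proof.* Since $T/Q=T\oplus T^2$ and $1/Q=1+(1-T)T/Q$, each $T^i/Q$ is an integer polynomial in words.

Put $s=1/(1+T)$, $s'=1/(1+T^3)$ and $D=1-3s(1-s)$. Then $s'=s^3/D$ and $T^i/Q=(1-s)^is^{2-i}/D$. Expanding $(1-D)^3=27s^3(1-s)^3$ gives
$$1/D=3-3D+D^2+27(1-s)^3s'.$$
Thus $T^i/Q\in\mathbb Z[s,s']$. The remaining claims follow from the definitions and (3.1). ∎

**Lemma 3.2.** *Let $x$ be tame. For every sufficiently large $\nu$, there is a list for which $\varpi(T)^\nu x\Pi$ has an expansion with coefficients in $\mathbb Z[\frac12]\cap[-\frac12,\frac12]$.*

*Proof.* It suffices to find a list for which $2\varpi\Pi$ has coefficients in $\{0,\pm1\}$. One then concatenates $\nu$ copies of it with a list for $x$.

Write $2\varpi=g(s,s')$ with $g$ an integer polynomial. Regard $r=s'D-s^3$ as a polynomial on the unit square, where $|r|\le1$. Its zero set in the square is the curve parametrised by $T\in[0,\infty]$, and $|g|\le\frac89$ on that curve. For large $n$, the polynomial $h=g(1-r^2)^n$ therefore satisfies $|h|<1$ on the whole square, and it still represents $2\varpi$.

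For large $J$, write
$$h=\sum\beta_{ij}\,s^{J-i}(1-s)^i\,s'^{\,J-j}(1-s')^j,\qquad\beta_{ij}\in\mathbb Z.$$
The Bernstein coefficients $\beta_{ij}/\binom Ji\binom Jj$ differ from values of $h$ by $O(1/J)$. Hence $|\beta_{ij}|\le\binom Ji\binom Jj$ for large $J$.

Take the list consisting of $J$ copies of $T$ and $J$ copies of $T^3$. Then $2\varpi\Pi=\sum\beta_{ij}T^i(T^3)^j$. Distribute each $\beta_{ij}$ among the $\binom Ji\binom Jj$ corresponding monomials. ∎

Let $\mathcal E\subset\mathbb K$ be the set of sums of at most two terms of the form
$$\pm1,\qquad\pm1/Q(b),\qquad\pm b/Q(b),\qquad\pm\chi(b,y)\qquad(b,y\in B).$$
Let $\mathcal E'=\{x_0(x_1x_2+x_3x_4):x_i\in\mathcal E\}$.

**Proposition 3.3.** *There are an integer $\nu\ge1$ and a power of two $d\ge4$ such that*
$$\eta(T)=\frac{T^{1+2d^2}(1-T^d)\,\gamma(T)\,\varpi(T)^\nu}{Q(T)\,Q(T^d)\,Q(T^{2d^2})}\tag{3.2}$$
*has the following property. For all $a\in B$ and $x,x'\in\mathcal E'$,*
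$$1+\eta(a)x'\in\mathcal G\qquad\text{and}\qquad\frac{\eta(a)x}{1+\eta(a)x'}\in\mathcal E.$$

*Proof.* At first, treat $a$, the weights occurring in $x,x'$, and two further symbols $A,\delta$ as independent variables. Then $x$ and $x'$ range over finitely many tame functions. For an integer $\mu$ and a list $p_1,\dots,p_k$ to be chosen, set
$$W=1-\delta+\mu\delta(1+a)(1+A)\Pi,\qquad G=\frac{\varpi(a)^\nu}{Q(a)Q(A)Q(\delta)},$$
$$s_0=a\,(x+\gamma(a)x')\,GW,\qquad s_1=-xGW.$$
By Lemma 3.1, each $s_i$ has the form $\varpi(a)^\nu(R+\mu R'\Pi)$. Here $R$ and $R'$ belong to a finite set of tame functions which does not depend on $\nu$, $\mu$ or the list.

Choose $\nu$ and the list so that Lemma 3.2 applies to every $R'$ and every $\varpi(a)^\nu R$ has an integer expansion. Then choose $\mu=2^{m-1}$ large. For all $x,x'$, this gives
$$s_i=\sum_\alpha c_{i,\alpha}p^\alpha,\qquad c_{i,\alpha}\in\mathbb Z,\quad|c_{i,\alpha}|<\mu .$$

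Let $\Omega=\mathbb F_2\times\mathbb F_2^k\times\mathbb F_2^m$ and $2d=|\Omega|$. Substitute the given weights for the variables, and put $A=a^d$ and $\delta=A^{2d}$. Each $p_j$ becomes an element of $B$.

Choose $g:\Omega\to\{0,1\}$ with $g(0)=0$, taking the value $1$ at exactly $\mu-c_{i,\alpha}$ of the $2\mu$ points over $(i,\alpha)$. For each non-zero linear form $\ell$, put
$$n_\ell=2d-\sum_eg(e)(-1)^{\ell(e)}>0.$$
Fourier inversion gives $\sum_\ell n_\ell\,\ell(e)=d\,(2d+g(e))$ for $e\ne0$.

Apply Lemma 2.1 to the following data:

- $n_\ell$ copies of each non-zero form $\ell$, each carrying the weight $a$;
- the coordinate forms $\alpha_j$, carrying the weights $p_j$;
- the first coordinate as the distinguished form.

A point $e\ne0$ over $(i,\alpha)$ contributes $\delta A^{g(e)}p^\alpha$, and the origin contributes $1$. Therefore
$$V_0=1-\delta+\mu\delta(1+A)\Pi+\delta(1-A)s_0,\qquad V_1=\mu\delta(1+A)\Pi+\delta(1-A)s_1 .$$
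Put $y=V_1/V_0\in B$. Since $\eta(a)=a\gamma(a)\delta(1-A)G$, it follows that
$$W\,(1+\eta(a)x')=V_0+aV_1=V_0(1+ay)\in\mathcal G .$$
The case $x'=0$ gives $W\in\mathcal G$, which proves the first claim.

Let $y_0$ be the weight obtained with the same $x'$ and with $x=0$. Then
$$\chi(a,y)-\chi(a,y_0)=\frac{\gamma(a)\,\delta(1-A)\,axGW}{W(1+\eta(a)x')}=\frac{\eta(a)x}{1+\eta(a)x'}.$$
This proves the second claim. ∎

## 4. A positivity theorem

Proposition 3.3 produces elements of $\mathcal G$ of bounded complexity. This section removes that bound. Fix $\eta$ and put
$$\mathcal X=\{\eta(a)x:a\in B,\ x\in\mathcal E\}.$$
Let $S\subset\mathbb K$ be the ring generated by $\mathcal X$, and let $S^+$ be the ideal generated by $\mathcal X$. Elements of $S^+$ tend to $0$ as $t\to\infty$, so $S/S^+=\mathbb Z$.

For $X\in\mathcal X$ and $f\in X\mathcal E$, Proposition 3.3 gives
$$X(\mathcal E\mathcal E+\mathcal E\mathcal E)\subset\mathcal E,\qquad1+f\in\mathcal G,\qquad f/(1+f)\in\mathcal E.\tag{4.1}$$

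**Lemma 4.1.** *Let $X=(X_1,\dots,X_n)\in\mathcal X^n$. Then $1\pm X^\alpha\in\mathcal G$ for all $\alpha\neq0$. Moreover, there is $D$ such that $1+f(X)\in\mathcal G$ for every integer polynomial $f=\sum_{|\alpha|\ge D}c_\alpha T^\alpha$ with $|c_\alpha|\le2^{|\alpha|/2}$.*

*Proof.* By (4.1) and induction on $|\alpha|$, one has $cX^\alpha\in\mathcal E$ for every integer $c$ with $|c|\le2^{|\alpha|}$. The first claim follows.

Next, suppose that $h_i$ is a sum of $n_i$ elements of $\mathcal E$, where $\sum n_i2^{-i}\le1$ and the sum is finite. Then $\sum X_j^ih_i\in\mathcal E$. To see this, add a zero term at the highest level if $n_i$ is odd there; this preserves the inequality. Combine the terms at that level in pairs using (4.1), and induct.

Assign each term $c_\alpha X^\alpha$ of $f(X)$ to an index $j$ for which $\alpha_j$ is maximal. With $i=\lfloor|\alpha|/2n\rfloor$, that term lies in $X_j^i\mathcal E$. At most $(2n(i+1))^n$ terms have a given $i$. For large $D$, the preceding paragraph therefore gives
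$$f(X)=f_1+\dots+f_n,\qquad f_j\in X_j^n\mathcal E.$$

It remains to show that $1+f_1+\dots+f_k\in\mathcal G$ whenever $f_j\in X_j^k\mathcal E$ for $j\le k$. Write
$$1+\sum_{j\le k}f_j=(1+f_k)\Big(1+\sum_{j<k}f_j\Big(1-\frac{f_k}{1+f_k}\Big)\Big).$$
By (4.1), the first factor lies in $\mathcal G$, and the $j$-th summand in the second factor lies in $X_j^{k-1}\mathcal E$. Induction on $k$ completes the proof. ∎

Let $\Sigma$ be the set of ring homomorphisms $\varphi:S\to\mathbb C$ with $|\varphi(X)|\le1$ for all $X\in\mathcal X$. It is compact in the topology of pointwise convergence.

**Theorem 4.2.** *If $k\in1+S^+$ and $\varphi(k)>0$ for all $\varphi\in\Sigma$, then $k\in\mathcal G$.*

*Proof.* Write $k=k_0(X_1,\dots,X_n)$ with $X_i\in\mathcal X$, $k_0\in\mathbb Z[T_1,\dots,T_n]$ and $k_0(0)=1$. Let $J$ be the ideal of integer polynomial relations among the $X_i$. Its elements vanish at $0$. By compactness of a product of discs, the list of $X_i$ can be enlarged so that $k_0$ avoids $(-\infty,0]$ on the common zeros of $J$ in the closed unit polydisc.

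*Step 1: a zero-free representative.* Let $\mathbb A$ be the Banach algebra of real power series in $T_1,\dots,T_n$ with absolutely summable coefficients. The complex characters of $\mathbb A/\overline{\mathbb RJ}$ are evaluations at the common zeros just described. By holomorphic functional calculus, $k_0$ has a logarithm in this quotient. Since $\exp\mathbb A$ is open, there are $r\in J$, an integer $m\ge1$ and $L\in\mathbb A$ with
$$k_0+r/m=e^L,\qquad L(0)=0 .$$

For a real formal power series $\beta$, put
$$h=\frac1m+e^L\sum_{j\ge1}\frac{\beta^jr^{j-1}}{j!},\qquad\text{so that}\qquad k_0+rh=e^{L+\beta r}.$$
The coefficient $h_\alpha$ is $\beta_\alpha$ plus a quantity depending only on coefficients of $\beta$ of lower degree. Choose the $\beta_\alpha\in[0,1)$ inductively so that every $h_\alpha$ is an integer. Then $\beta$ and $h$ converge in the open unit polydisc, and $k_0+rh$ has no zeros there.

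Truncating $h$ gives $k_1\in\mathbb Z[T]$ with $k_1(0)=1$ and $k_1(X)=k$, having no zeros on the closed polydisc of radius $\frac9{10}$.

*Step 2: removal of the low-order terms.* Formally, $k_1=\prod_{\alpha\ne0}(1-T^\alpha)^{e_\alpha}$ with $e_\alpha\in\mathbb Z$. Cauchy's estimates for $\log k_1$, together with Möbius inversion, give $\sum|e_\alpha|(\frac45)^{|\alpha|}<\infty$. Hence
$$k_1\prod_{0<|\alpha|<D}(1-T^\alpha)^{-e_\alpha}\longrightarrow1\qquad(D\to\infty)$$
uniformly on the polydisc of radius $\frac45$.

Fix a large $D$. Replace each factor $(1-T^\alpha)^{-1}$ in this finite product by $\prod_{j<K}(1+T^{2^j\alpha})$, with $K$ large. This gives a finite product $k_2$ of factors $1\pm T^\alpha$ such that $k_1k_2=1+f$, where $f$ vanishes to order $D$ and $|f|\le1$ on that polydisc.

The coefficients of $f$ are bounded by $(\frac54)^{|\alpha|}\le2^{|\alpha|/2}$. By Lemma 4.1, both $k_2(X)$ and $1+f(X)$ lie in $\mathcal G$. Hence so does $k$. ∎

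## 5. A criterion for ratios of heat traces

This section converts Theorem 4.2 into a form which can be checked without describing $S$.

A *cusp* is a valuation $|\cdot|$ on $\mathbb K$, of any rank and written multiplicatively, which has residue characteristic $p>0$ and satisfies $|X|<1$ for all $X\in\mathcal X$. At a cusp, $\equiv$ denotes equality in the residue field unless another modulus is given.

A *real point* is an element $\varphi\in\Sigma$ with $\varphi(S^+)\ne0$. Let $S_\varphi$ be the localisation of $S$ at $\ker\varphi$. If $x$ or $1/x$ lies in $S_\varphi$, then $x$ has a *value* in $\mathbb C\cup\{\infty\}$. Values respect rational operations away from their points of indeterminacy.

**Lemma 5.1.** *At a cusp, every $y\in B$ satisfies $|y|\le1$ and $|2\bar y|\le1$, and $y\equiv0$ or $y\equiv1$.*

*Proof.* Suppose that $x\in B$ has $|x|>1$. Then $x\oplus x^k=x^{-1}(1+O(x^{1-k}))$, and $z^{\oplus n}=nz+O(z^3)$ whenever $|z|<1$. Given integers $j$ and $n,K\ge1$, it follows that for large $m$ and $k$ the element $x'=x^{m+j}\big((x\oplus x^k)^m\big)^{\oplus n}$ of $B$ satisfies
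$$|x'-nx^j|\le|x|^{-K}.\tag{5.1}$$
The same statement holds with $\bar B$ in place of $B$.

Suppose that $|y|>1$. One may assume $|py|\le1$. Otherwise, choose $z\in B$ with $|z-p|\le|y|^{-1}<|p|$, and replace $y$ by $z\oplus y$, which has absolute value $|p|^{-1}$.

Use (5.1) with $n=p^K-1$ and $j=-1$ to find $y'\in B$ with $|1+yy'|\le|y|^{-K}$. The numerators and denominators of $\gamma$ and $\eta$ have leading coefficients $\pm1$. Hence $|\eta(y)\chi(y,y')|\ge|y|^{K+\deg\eta}$. For large $K$, this contradicts the definition of a cusp.

If $|2\bar y|>1$, then (5.1) gives $u\in\bar B$ with $|u-(2p-1)|<|2|$. Thus $|1+u|<|2|$ and $|\bar u|>1$, which has just been excluded.

Finally, $|\eta(y)|<1$ forces $y\equiv0$ or $y^d\equiv1$. If $y\not\equiv0,1$, then $p$ is odd and some power of $y$ is $\equiv-1$. The bar of that power violates the second inequality. ∎

**Lemma 5.2.** *At a real point $\varphi$, every weight has a value, and some element of $B$ has value in $(0,1)$. One of the following holds:*

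- (α) *all weights have values in $[0,\infty]$;*
- (β) *all weights have values in $[-1,1]$.*

*Moreover, $\varphi(S)\subset\mathbb R$.*

*Proof.* By (4.1), $(\eta(a)x)^3\in\eta(a)\mathcal X$ for $x\in\mathcal E$. Hence $\varphi(\eta(a))\ne0$ for some $a\in B$, and then $\mathcal E\subset S_\varphi$.

If $1/Q(a)$ had value $0$, a valuation dominating $S_\varphi$ would have $|a|>1$. Since $\deg\eta<0$, it would have $|\eta(a)|<1$, a contradiction. So $a\in S_\varphi$, and by (3.2) its value $a_0$ is not $0,\pm1,\pm i$.

For $y\in B$, it follows that $1/(1+ay)\in S_\varphi$, so $y$ has a value. Let $V$ be the closure of the set of these values. The bound $|\varphi(\eta(a)\chi(a,y))|\le1$ shows that $-1/a_0\notin V$. The set $V$ is closed under products and $\oplus$ wherever these are defined.

If $V$ has an element of modulus greater than $1$, then it contains $\infty$ and is closed under $x\mapsto x\oplus\infty=1/x$. Considering $a_0$ and $a_0\oplus a_0$ therefore yields $b\in V$ with $0<|b|<1$.

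Let $x\in V$ be finite and let $s>0$. Let $k\to\infty$ along a sequence with $b^k/|b|^k\to1$. Then
$$(b^kx)^{\oplus\lfloor s|b|^{-k}\rfloor}\to\tanh(sx).$$
Hence $V\supset\tanh(C)$, where $C$ is the convex cone generated by the finite elements of $V$. The powers of a non-real number generate the cone $\mathbb C$, and $-1/a_0\in\tanh(\mathbb C)$. So $V\subset\mathbb R\cup\{\infty\}$. Since $b^2\in V$, some element of $B$ has value in $(0,1)$.

If $V$ contains a negative number, then it contains $[-1,1]$. It then contains nothing else, since otherwise inversion would give $V=\mathbb R\cup\{\infty\}$. This proves the dichotomy for $B$. To extend it to an arbitrary weight $y$, choose $y_1\in B$ with value in $(0,1)$ and use $\bar y^k\bar y_1\in\bar B$ for all $k$.

Finally, $\chi(b,y)$ has a real value for all $b,y\in B$, by its definition in case (α) and by (3.1) in case (β). Thus $\varphi$ is real on $\mathcal X$. ∎

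**Theorem 5.3.** *Let $y_1,\dots,y_r\in B$ and $F\in\mathbb K$ satisfy the following conditions.*

1. *$F$ is a quotient of two integer polynomials in the $y_i$ with constant term $1$. It is also such a quotient of polynomials in the $\bar y_i$.*
2. *At every cusp, either $|y_i|^2<|2|$ for all $i$, or $|\bar y_i|^2<|2|$ for all $i$.*
3. *At every real point, $F$ has a finite positive value.*

*Then $F\in\mathcal G$.*

*Proof.* Let $S_0=(1+S^+)^{-1}S$, and let $\mathcal O$ be its integral closure in $\mathbb K$. Every maximal ideal of $S_0$ contains $S^+$ and a prime number. By the valuative criterion for integrality, $\mathcal O$ consists of the elements satisfying $|x|\le1$ at every cusp. By condition 2, the ring
$$R=S_0\big[\,y_i,\ \bar y_i,\ \tfrac12y_i^2\bar y_i^2\ :\ 1\le i\le r\,\big]$$
is finite over $S_0$.

Let $\mathfrak m$ and $\bar{\mathfrak m}$ be the ideals of $R$ generated by the $y_i$ and the $\bar y_i$, respectively. Every maximal ideal of $R$ is the centre of a cusp, and so contains exactly one of them.

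*Step 1: $(\mathfrak m\bar{\mathfrak m})^n\subset S^+S_0$ for some $n$.* Let $a$ be one of the $y_j$, and put $S'=S_0[1/\eta(a)]\supset\mathcal E$. Checking at cusps shows that each $Q(a^k)$ is a unit of $\mathcal O$ and that $a^2(1-a)/2\in\mathcal O$. Thus $a$, $1-a^2$ and $2$ are units of $\mathcal O[1/\eta(a)]$.

This ring is integral over $S'$, so any of its units which lies in $S'$ is a unit of $S'$. Apply this successively to
$$2,\quad1/Q(a),\quad a,\quad\gamma(a),\quad\chi(a,y_i),\quad1+y_i.$$
One obtains $a\in S'$, then $y_i\in S'$, and then $\bar y_i\in S'$ by (2.1). Hence $R\subset S'$. By finiteness, there is $k$ such that the ideal $\mathfrak c=\sum_j\eta(y_j)^kR$ lies in $S^+S_0$.

Let $\mathfrak q\supset\mathfrak c$ be a prime of $R$, and localise at a maximal ideal containing it. If that maximal ideal contains $\mathfrak m$, then $\eta(y_j)$ is a unit times a power of $y_j$. So $\mathfrak q\supset\mathfrak m$.

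If it contains $\bar{\mathfrak m}$, then $1-y_j$ is a unit times $2\bar y_j$, and each $1+y_j^e$ is a unit times $2$. Since $d$ is a power of two, (3.2) gives $2\bar y_j\in\mathfrak q$. As $y_j^2\bar y_j^2\in2R$, it follows that $\mathfrak q\supset\bar{\mathfrak m}$.

Thus the finitely generated ideal $\mathfrak m\bar{\mathfrak m}$ lies in the radical of $\mathfrak c$, which proves Step 1.

*Step 2: matching finite expansions.* Let $Y$ be the localisation of $\mathbb Z[y_1,\dots,y_r]$ at the polynomials with constant term $1$, and let $\mathfrak n\subset Y$ be generated by the $y_i$. Define $\bar Y$ and $\bar{\mathfrak n}$ likewise from the $\bar y_i$. Every word in the $y_i$ lies in $\mathfrak n$, and its bar lies in $\bar{\mathfrak n}$.

Put $\pi(T)=T\oplus T^2$, which maps $\mathbb R\cup\{\infty\}$ into $[-\frac13,1]$. Put $z=(\pi(y_1)^{2n})^{\oplus n}$, so that $z\in\mathfrak n^n$ and $\bar z\in\bar{\mathfrak n}^n$. For $\alpha\ne0$, write $\bar y^\alpha=\prod\bar y_i^{\alpha_i}$ and define
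$$g_\alpha=\frac{1+\pi(y^\alpha)}{1+\pi(y^\alpha)z},\qquad g'_\alpha=\frac{1+\pi(\bar y^\alpha)}{1+\pi(\bar y^\alpha)\bar z}.$$
These have finite positive values at all real points. By (2.1), they lie in $\mathcal G$ and satisfy
$$g_\alpha\equiv1+y^\alpha \pmod{\mathfrak n^{|\alpha|+1}},\qquad g_\alpha\equiv1 \pmod{\bar{\mathfrak n}^n},$$
with the symmetric congruences for $g'_\alpha$.

By condition 1, $F$ can now be corrected order by order, first in $Y$ and then in $\bar Y$. This gives a finite product $g$ of the $g_\alpha^{\pm1}$ and $g_\alpha'^{\pm1}$ such that $F'=gF$ lies in both $1+\mathfrak n^n$ and $1+\bar{\mathfrak n}^n$. Then $F'-1$ belongs to $(\mathfrak m\bar{\mathfrak m})^n$ locally at every maximal ideal of $R$, and hence globally. By Step 1, $F'=P_0/P_0'$ with $P_0,P_0'\in1+S^+$.

*Step 3: positivity.* At each real point, condition 3 gives $F'=P/P'$ with $P,P'\in S$ and $\varphi(P')\ne0$. After multiplication by an element of $S^+$ not killed by $\varphi$, both lie in $S^+$.

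By compactness, there are finitely many such fractions $P_i/P'_i$, $i\ge1$, for which $P'_0,P'_1,\dots$ have no common zero on $\Sigma$. Then
$$F'=\frac{\sum_{i\ge0}P_iP'_i}{\sum_{i\ge0}P_i'^2}.$$
The numerator and denominator lie in $1+S^+$. They are positive at real points, by Lemma 5.2 and the positivity of $F'$, and they equal $1$ at the remaining point of $\Sigma$. Theorem 4.2 gives $F'\in\mathcal G$, and hence $F\in\mathcal G$. ∎

## 6. The heat trace of $O_0$

This section proves Theorem 1.1. For $\lambda\in2^{\mathbb Z}3^{\mathbb Z}$, define the following functions.

- $a_\lambda,b_\lambda,c_\lambda\in B$ are the weights of the antipodal maps of $S^1,S^3,S^5$, each of radius $\lambda^{-1/2}$.
- $\bar v_\lambda$ is the weight of $\rho$ on $\mathbb{RP}^3$ of radius $\lambda^{-1/2}$.
- $\bar w_\lambda$ is the weight of $\rho$ on $\mathbb{RP}^5$ of radius $2\lambda^{-1/2}$.

When the subscript $\lambda$ is omitted, the superscripts $'$, $*$ and $''$ indicate the scales $2\lambda$, $3\lambda$ and $4\lambda$. The identities (A1)–(A11) between these functions are proved in Appendix A.

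Put
$$E_\lambda=\frac{w\,(1+ab^2)}{v\,(1+b)},\qquad F=(1+a_1)^3\cdot\frac{1+w_{144}v_1}{2}\cdot\frac{E_{72}^2}{E_{144}}.$$
By (A11), $E_\lambda\in\mathcal G$. Also
$$Z_{O_0}=Z_{\mathbb{RP}^5}\,Z_{\mathbb{RP}^3}\cdot\tfrac12(1+w_{144}v_1).$$
It therefore suffices to prove that $F\in\mathcal G$. The next three lemmas supply the hypotheses of Theorem 5.3.

Call a monomial in the functions $\bar a_\lambda,\bar b_\lambda,\bar c_\lambda,v_\lambda,w_\lambda$ *free* if it contains a factor $\bar a_\lambda$. Free monomials lie in $\bar B$.

**Lemma 6.1.** *$F=(1+i)/(1+i')$, where $i$ and $i'$ are integer combinations of free monomials.*

*Proof.* In the ring spanned by all monomials, the free ones span an ideal. Its elements tend to $0$ as $t\to0$. Invert the elements congruent to $1$ modulo this ideal, obtaining a ring $\mathcal A$ with an ideal $I$ contained in its Jacobson radical. In this proof, $\equiv$ denotes congruence modulo $I$, and $x\sim y$ means $x/y\in1+I$. The claim is that $F\sim1$.

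By (A2), $\bar b\in I$. Thus
$$1+a\sim1+b\sim1+ab\sim1+ab^2\sim2.$$
Equations (A3) and (A9) give $v'\sim2v$ and $v^*\sim3v$. Hence $v_\lambda\sim\lambda x$, where $x=v_1$.

Put $e_\lambda=v_\lambda/4w_\lambda$, so that $E_\lambda\sim1/4e_\lambda$. Dividing (A10) by $12$ shows that $e_\lambda\in\mathcal A$ and $e_\lambda\equiv1-v_{\lambda/12}$. Consequently
$$e_{144}\equiv1-12x,\quad w_{144}e_{144}\equiv36x,\qquad e_{72}\equiv1-6x,\quad w_{72}e_{72}\equiv18x.$$
It follows that $e_{72}\big(1+2x(3+w_{72})\big)\equiv1$, so $e_{72}$ is a unit. Moreover
$$(1+w_{144}x)\,e_{144}\equiv1-12x+36x^2\equiv e_{72}^2 .$$
Therefore $F\sim(1+w_{144}x)e_{144}/e_{72}^2\sim1$. ∎

**Lemma 6.2.** *At every cusp, one of the following holds:*

- *$|y|^2<|2|$ for every $y\in\{a_\lambda,b_\lambda,\bar v_\lambda,\bar w_\lambda\}$ and every $\lambda$;*
- *$|u|^2<|2|$ for every free monomial $u$.*

*Proof.* By Lemma 5.1, each $a_\lambda$ has residue $0$ or $1$. These residues all agree, as follows.

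If $a'\equiv0$, then $a\equiv0$ by (A1). Suppose that $a'\equiv1$. The identity
$$\frac{1-a'^2}{1+a'^4}=1-a'(a'\oplus a'^3)$$
gives $|1-a'^2|\le|1+a'^4|\le\max(|1-a'^2|^2,|2|)$. Thus $|1\pm a'^2|\le|2|$, and (A1) gives $a\equiv1$. Finally, (A6) shows that $a^*\equiv a$.

*Case 1: all $a_\lambda\equiv1$.* By (A1), $\bar a''^{\,4}=1-a^4$. So $|\bar a_\lambda|<1$ for all $\lambda$, and
$$|\bar a_\lambda|^2=|2\bar a_{\lambda/2}|<|2|.$$
For any monomial $m$, Lemma 5.1 gives $|\bar a_\lambda m|^3=|\bar a_\lambda|^2|\bar a_\lambda m^3|<1$. Thus every free monomial has absolute value less than $1$. It follows that $|\bar a_\lambda m|^2=|2|\,|\bar a_{\lambda/2}m^2|<|2|$.

*Case 2: all $a_\lambda\equiv0$.* Now $|a|^2=|2a'|<|2|$ at every scale, and hence $|a|^4<|8|$. Let $\mathfrak d$ be the ideal $\{x:|x|^2<|8|\}$ of the valuation ring. It contains the product of any two of the $a_\lambda$.

By (A2), $|b|\le|a|$ at every scale, and then $|b|\le|aa'|$. So $b\in\mathfrak d$. With $H$ as in (A4), the quantities $K=H/(1+b)$ and $v/v''$ are therefore $\equiv1\pmod{\mathfrak d}$. Substituting (A4) into (A5) gives
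$$(K-v)(1+b)=(1+c)\,b\,(4K''v/v''-v).$$
Since $|c|\le1$, this yields $v\equiv1\pmod{\mathfrak d}$. If $p\ne3$, then (A4) gives $w\equiv1\pmod{\mathfrak d}$.

Suppose that $p=3$, so that $\mathfrak d$ is the maximal ideal. Equations (A1) and (A2) give $|b|=|a|^3$ at every scale. Equation (A6) gives $|aa^*|=|a^4+a^{*4}|$, so either $|a^*|=|a|^3$ or $|a|=|a^*|^3$. In both cases $|b^*|\le|a|$.

Now (A7) gives $|b+a^*|<|a^*|$. Hence $b/a^*\equiv-1$, $|a^*|=|a|^3$ and $b^*/a\equiv0$. Dividing (A8) by $aa^*$ yields $-1/w''\equiv-1$. Since $\lambda$ is arbitrary, again $w\equiv1$ at every scale.

For every $p$, therefore, $v\equiv w\equiv1\pmod{\mathfrak d}$. This implies $|\bar v|^2<|2|$ and $|\bar w|^2<|2|$. ∎

**Lemma 6.3.** *$F$ has a finite positive value at every real point.*

*Proof.* Denote functions and their values by the same letters. By (A1), $a^2=2a'/(1+a'^2)$. This forces first $|a|\le1$ and then $a\in[0,1]$ at every scale. By (A4),
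$$E_\lambda=\frac{(3+w)(1+ab^2)}{4H}.$$
The formula for $H$ shows that $H/(1+ab^2)$ has a finite positive value whenever the weights $a'b'$ and $ab^2$ have values in $[0,\infty]$.

*Case (α).* That condition holds, and $v,w\in[-1,1]$. It suffices to exclude the value $-1$.

Both projective spaces carry commuting involutions $\rho_1,\rho_2$ such that $\rho_1$, $\rho_2$ and $\rho_1\rho_2$ are all conjugate to $\rho$. Choose a free involution $(P,\sigma)$ whose weight has bar $u\in(0,1)$. On the manifold $(\mathbb{RP}^3\times P)/(\rho_1,\sigma)$, the weight of the involution induced by $\rho_2$ has bar
$$\frac{v(1+u)}{1+vu}.$$
If $v=-1$, this is less than $-1$, contrary to (α). The same argument applies to $w$.

*Case (β).* Here all bars of weights, including $v$ and $w$, lie in $[0,\infty]$. The first task is to show that $b\in[0,1]$.

If $a<1$, then $a'<1$, and (A2) gives $|b'|\le a'$. A second application of (A2) gives $b\ge0$.

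If $a=1$, then $\bar a$ vanishes at all scales $2^j\lambda$. At those scales,
$$\bar a\bar b=\frac{\bar a^2+\bar a\bar a'\bar b'}{1+\bar a\bar a'\bar b'}\in[0,1].$$
Hence $\bar b=\bar a\oplus\bar a'\bar b'$ is finite at all those scales. It follows that $\bar a'\bar b'=0$, so $\bar b=0$ and $b=1$.

Thus $H$ is finite and positive, and it remains to show that $v$ and $w$ are finite. If $v=\infty$, then (A4) gives $w=-3$, which is impossible. If $w=\infty$, then $v\neq0$ by (A4), so $v''\ne0$ by (A3), and $1/w''$ is finite. The left side of (A5) is then negative and the right side is non-negative, a contradiction. ∎

*Proof of Theorem 1.1.* Let $y_1,\dots,y_r$ be the following elements of $B$:

- $a_1$;
- $a_1\oplus y$, for $y\in\{a_\lambda,b_\lambda,\bar v_\lambda,\bar w_\lambda\}$ and $\lambda\in\{1,72,144\}$;
- $a_1\bar u$, for each free monomial $u$ occurring in Lemma 6.1.

Their bars are $\bar a_1$, $\bar a_1\bar y$ and $\bar a_1\oplus u$.

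Since $\frac12(1+w_{144}v_1)=1/(1+\bar w_{144}\oplus\bar v_1)$, the function $F$ is a quotient of integer polynomials with constant term $1$ in the weights $y$ of the second item. Together with Lemma 6.1 and the identities
$$y=(a_1\oplus y)\oplus(-a_1),\qquad u=(\bar a_1\oplus u)\oplus(-\bar a_1),$$
this proves condition 1 of Theorem 5.3.

Condition 2 follows from Lemma 6.2, using $|\bar u|\le1$ from Lemma 5.1 and the fact that each $\bar a_1\bar y$ is a free monomial. Condition 3 is Lemma 6.3.

Hence $F\in\mathcal G$, so $Z_{O_0}=Z_M/Z_N$ for some manifolds $M$ and $N$. Equivalently, $O_0\times N$ is isospectral to $M$. ∎

**Remark 6.4.** For each $k$, the spaces $(O_0\times N)^j\times M^{k-j}$, $0\le j\le k$, are connected and mutually isospectral. Their maximal isotropy orders are $1,2,\dots,2^k$. Thus a manifold can be isospectral to an orbifold with arbitrarily large isotropy groups.

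## Appendix A. Formulae for the weights of spheres and projective spaces

Put $q=e^{-\lambda t}$ and $m_k=\sum_{n\in\mathbb Z}n^{2k}q^{n^2}$. Write $m_k=m_k^e+m_k^o$ for the splitting into even and odd $n$.

The trace of an orthogonal matrix $g$ on harmonic polynomials has generating function $(1-z^2)/\det(1-zg)$. With the radii of §6, this gives the following data.

| Space | Eigenvalues | Multiplicity | Trace of $\rho$ |
|---|---|---|---|
| $S^3$ | $\lambda(n^2-1)$, $n\ge1$ | $n^2$ | $1$ for odd $n$ |
| $S^5$ | $\lambda(n^2-4)$, $n\ge2$ | $(n^4-n^2)/12$ | not needed |
| $\mathbb{RP}^5$ | $\lambda(n^2-1)$, $n\ge1$ | $(4n^4-n^2)/3$ | $n^2$ |

The antipodal map acts by $(-1)^{n-1}$ on $S^3$ and by $(-1)^n$ on $S^5$. Hence
$$a=\frac{m_0^o}{m_0^e},\quad b=\frac{m_1^e}{m_1^o},\quad c=\frac{m_2^o-m_1^o}{m_2^e-m_1^e},\quad v=\frac{m_0^o}{m_1^o},\quad w=\frac{3m_1}{4m_2-m_1}.$$
Put
$$r=\frac{m_0}{m_1}=\frac{v(1+\bar b)}{1-\bar a},\qquad H=1+(3+2a'^2)ab^2+\frac{8a'b'(1-aa')+4aa'(1-a'^2)}{(1+a'b')^2}.$$

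**Proposition A.1.** *The following identities hold.*
$$a^2=a'\oplus a',\qquad\text{equivalently}\qquad\bar a'^2=\bar a\oplus\bar a;\tag{A1}$$
$$b=a(a'\oplus b'),\qquad\text{equivalently}\qquad\bar b=\bar a\oplus\bar a'\bar b';\tag{A2}$$
$$v'=v(1+a'b');\tag{A3}$$
$$\frac3w+1=\frac{4H}{v(1+b)};\tag{A4}$$
$$\Big(\frac1w-1\Big)(1+b)=\frac{4(1+c)b}{w''};\tag{A5}$$
$$(1-aa^*)^4=(1-a^4)(1-a^{*4});\tag{A6}$$
$$\frac{a(b+a^*)}v=\frac{3a^*(b^*+a)}{v^*};\tag{A7}$$
$$\frac{ab(1+ca^*)}{vw''}=\frac{a^*}{v^*}\Big[\Big(\frac{3ab}v-1\Big)b^*+\Big(\frac3v-1\Big)a\Big];\tag{A8}$$
$$r^*(1-\bar a^*\bar b)=3r(1-\bar a\bar b^*);\tag{A9}$$
$$\frac{r^*}w\Big(1+\bar a^*\big(\bar c(1-w)-\bar bw\big)\Big)=12(1+\bar b\bar b^*)-r(1-\bar a\bar b^*).\tag{A10}$$
*Moreover,*
$$w/v\in\mathcal G.\tag{A11}$$

*Proof.* The map $(n,k)\mapsto(x,y)=(n+k,n-k)$ is a bijection from $\mathbb Z^2$ onto the pairs of equal parity, and $x^2+y^2=2(n^2+k^2)$. Sum each of the functions $1$, $x^2+y^2$ and $x^4-x^2y^2$ against $q^{x^2+y^2}$, separately over odd and even pairs. This gives
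$$(m_0^o)^2=2m_0'^om_0'^e,\qquad(m_0^e)^2=(m_0'^e)^2+(m_0'^o)^2,$$
$$m_0^om_1^o=2m_1'^om_0'^e(1+a'b'),\qquad m_0^em_1^e=2m_1'^om_0'^e(a'+b'),$$
$$m_0^om_2^o-(m_1^o)^2=16\,m_1'^om_1'^e,\qquad m_0^em_2^e-(m_1^e)^2=8\big((m_1'^e)^2+(m_1'^o)^2\big).$$
The first two lines give (A1)–(A3). The third then gives
$$\frac{vm_2}{m_1^o}=1+ab^2+\frac{8a'b'+4aa'(1+b'^2)}{(1+a'b')^2}.$$
By (A1) and (A2), $(1+a'^2)b^2=2a'(a'\oplus b')^2$, so the right side equals $H$. Since $3/w+1=4m_2/m_1$, this proves (A4).

From $m_k^e=4^km_k''$, one obtains $m_2^e-m_1^e=3m_1^e/w''$. Combined with $4(m_2-m_1)=3m_1(1/w-1)$, this proves (A5).

The function $a^2=\theta_2^2/\theta_3^2$ is the elliptic modulus $\kappa$ at nome $q^4$, and $a^{*2}$ is the modulus $\kappa_3$ at nome $q^{12}$. Thus (A6) is Legendre's cubic modular equation [1, Ch. 4]:
$$(\kappa\kappa_3)^{1/2}+\big((1-\kappa^2)(1-\kappa_3^2)\big)^{1/4}=1.$$

Next, write $\langle f\rangle=\sum_{n\equiv k\ (2)}f(n,k)\,q^{n^2+3k^2}$. The points $\zeta=n+k\sqrt{-3}$ in this sum form a lattice invariant under sixth roots of unity. So $\langle\zeta^2\rangle=\langle|\zeta|^2\zeta^2\rangle=\langle\zeta^4\rangle=0$. Taking real parts gives
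$$\langle n^2\rangle=3\langle k^2\rangle,\qquad\langle n^4\rangle=9\langle n^2k^2\rangle,$$
and therefore
$$\langle n^4-n^2\rangle=3\langle(3n^2-1)k^2\rangle,\qquad\langle4n^4-n^2\rangle=3\langle(12n^2-1)k^2\rangle.$$
Splitting the formulae for $\langle n^2\rangle$ and $\langle n^4-n^2\rangle$ into even and odd pairs gives (A7) and (A8). Writing the parity condition as $\frac12(1+(-1)^{n+k})$ in the formulae for $\langle n^2\rangle$ and $\langle4n^4-n^2\rangle$ gives (A9) and (A10).

Finally, at scale $\lambda$ the heat traces of $\mathbb{RP}^3$ and $\mathbb{RP}^5$ are
$$Z_3(\lambda)=\frac{m_0^o}{2qv},\qquad Z_5(\lambda)=\frac{m_0^o(1+b)}{2qvw}.$$
The formula for $(m_0^o)^2$ and (A3), both at scale $\lambda/2$, yield
$$\frac{Z_3(\lambda/2)^2}{Z_5(\lambda)}=m_0^e\cdot\frac{(1+ab)^2}{1+b}\cdot\frac wv .$$
Here $m_0^e$ is the heat trace of a circle, and $1+ab,\,1+b\in\mathcal G$. This proves (A11). ∎
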